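\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\free}{\textup{free}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Fext}{\mathcal{F}_{\textup{ext}}}
\newcommand{\Fav}{\mathsf{Fav}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{Brownian regularity for the KPZ equation with general initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
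We compare the solution of the KPZ equation with Brownian motion over distances of order $t^{2/3}$, for initial data subject only to a parabolic growth bound. For every $\eta>0$, an event of Wiener measure $\varepsilon$ has probability at most $D\varepsilon^{1-\eta}$ under the law of the increments, uniformly in $t\geq 1$. The Radon--Nikodym derivative is therefore bounded in every $L^p$. This answers a question of Corwin and Hammond. A general solution has no known Gibbs property. We cut the time interval in two and apply the soft Gibbs resampling of \cite{Wu21} to one curve from each part. An exact transformation of these two curves then replaces the profile at the cut by a Brownian motion.
\end{abstract}
\maketitle

\section{Introduction}

Brownian motion is invariant for the Kardar--Parisi--Zhang (KPZ) equation. A solution started from any other profile is expected to look Brownian at time $t$ over distances as long as $t^{2/3}$.

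For the narrow wedge solution this is well understood, because that solution is the top curve of a Gibbsian line ensemble. Corwin and Hammond \cite{CH16} constructed the ensemble and deduced that the scaled increments have a Radon--Nikodym derivative against Brownian motion which is tight in $t\geq1$. Wu \cite{Wu21} made the comparison quantitative, with Brownian bridge as the reference. An event of probability $\varepsilon$ for the bridge has probability at most $\varepsilon^{1-o(1)}$ for the affinely shifted curve.

In \cite[Section 1.2]{CH16}, Corwin and Hammond left open whether the comparison can be proved for completely general initial data. We take up a quantitative form of their problem.

\medskip
\noindent\textbf{Question:} Start the KPZ equation from an arbitrary profile and rescale it at time $t$. Does every event that is rare for Brownian motion stay nearly as rare for the solution, uniformly in $t$?
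\medskip

We show that it does. The proof combines the idea behind the soft jump ensemble of \cite{Wu21} with an identity for two curves, which we call the two-curve exchange.

\subsection{The KPZ equation}
Let $\xi$ be a space-time white noise. The Hopf--Cole solution of
\[
\partial_t\mathcal H=\tfrac12\partial_y^2\mathcal H+\tfrac12(\partial_y\mathcal H)^2+\xi
\]
is the logarithm of a solution of $\partial_tZ=\frac12\partial_y^2Z+Z\xi$. Write $Z(s,x;t,y)$ for the fundamental solution of the latter equation. An initial condition is a nonzero positive Borel measure $\mu$ on $\R$, and its solution is
\[
\mathcal H^\mu(t,y)=\log\int Z(0,x;t,y)\,\mu(dx).
\]
The narrow wedge is $\mu=\delta_0$, and an initial height function $f$ corresponds to $\mu=e^{f}dx$. We study the scaled increments
\[
\mathfrak h^{t,\mu}(y)\coloneqq t^{-1/3}\big(\mathcal H^\mu(t,t^{2/3}y)-\mathcal H^\mu(t,0)\big).
\]

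\begin{definition}\label{def:data}
Let $t,M\geq1$ and $\kappa\in(0,1)$, and put $J_r=[-rt^{2/3},rt^{2/3}]$. The class $\mathcal D_t(M,\kappa)$ consists of the measures $\mu$ with $0<\mu(J_M)<\infty$ and
\[
\mu(J_r)\leq \mu(J_M)\exp\Big(t^{1/3}\big(M+(1-\kappa)r^2/2\big)\Big)\qquad\text{for all } r\geq M.
\]
\end{definition}

No local regularity is assumed. These classes contain flat data and all nonzero finite measures on $J_M$, and they contain the data of \cite[Section 1.3]{CH16} after a change of constants. A growth condition of this type is needed, since the heat kernel at time $t$ decays only like $e^{-t^{1/3}r^2/2}$.

\subsection{Main result}
Let $C_0([a,b])$ be the space of continuous functions on $[a,b]$ which vanish at $a$. We write $\bP_\free$ for standard Wiener measure on this space and $\E_\free$ for its expectation.

\begin{theorem}\label{thm:main}
Let $s,M\geq1$ and $\kappa,\eta\in(0,1)$. There is a constant $D=D(s,M,\kappa,\eta)$ such that for all $t\geq1$, all $\mu\in\mathcal D_t(M,\kappa)$ and all Borel sets $A\subset C_0([0,s])$,
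\begin{equation}\label{eq:main}
\bP(\mathfrak h^{t,\mu}\in A)\leq D\,\bP_\free(A)^{1-\eta}.
\end{equation}
In particular, $\mathfrak h^{t,\mu}$ has a density with respect to $\bP_\free$. For every $p<\infty$, this density is bounded in $L^p(\bP_\free)$ uniformly over such $t$ and $\mu$.
\end{theorem}

\begin{remark}
The set $A$ may depend on $t$. So the theorem also controls events which concern the solution at distances of order one, and which are invisible in a scaling limit. Other intervals reduce to $[0,s]$ by translating $\mu$. We do not decide whether the density is bounded.
\end{remark}

\begin{corollary}\label{cor:limit}
Suppose that $t_i\to\infty$, that $\mu_i\in\mathcal D_{t_i}(M,\kappa)$, and that $\mathfrak h^{t_i,\mu_i}$ converges in law to $\mathfrak h$ in $C_0([0,s])$. Then $\bP(\mathfrak h^{t_i,\mu_i}\in A)\to\bP(\mathfrak h\in A)$ for every Borel set $A$, and $\mathfrak h$ satisfies \eqref{eq:main}.
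\end{corollary}

The corollary applies to the convergence of the KPZ equation to the KPZ fixed point \cite{QS,Vir,Wu23}.

Earlier comparisons for general initial data on this scale concern zero temperature. Hammond \cite{Ham2} divided a weight profile of Brownian last passage percolation into a random number of patches, and compared each patch with a Brownian bridge in $L^p$ for $p<3$. He conjectured that one patch suffices and that every $p$ is allowed. Calvert, Hammond and Hegde \cite{CHH} replaced the bridge by Brownian motion. Sarkar and Vir\'ag \cite{SV} proved absolute continuity for the KPZ fixed point. Tassopoulos and Sarkar obtained a quantitative modulus \cite{TS1} and mutual absolute continuity \cite{TS2}. For the Airy line ensemble, Dauvergne \cite{Dau} proved that the density is bounded. For the KPZ equation with general data, we know of no earlier comparison with Wiener measure on the scale $t^{2/3}$ that is uniform in $t$, even a qualitative one.

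\subsection{Gibbs resampling and the reflection difficulty}
This subsection and the next are informal. Let $\cL_1$ be the narrow wedge solution started from a point $x_0$. Given the second curve $\cL_2$ of its line ensemble and its own values outside an interval, $\cL_1$ is a Brownian bridge reweighted by $W=\exp(-\int e^{\cL_2-\cL_1})$.

The method of \cite{Wu21}, which adapts the jump ensemble of \cite{Ham1}, factors $W=W_{\textup{jump}}W_{\textup{rest}}$. The bridge weighted by $W_{\textup{jump}}$ alone is close to Brownian on the window of interest. The discarded factor is recovered by translating the curve upwards. A small translation is cheap even when the boundary data are atypical, since its cost is linear in the displacement.

Now let $\mu$ be supported to the right of $x_0$. The solution $h=\mathcal H^\mu(t,\cdot)$ satisfies
\begin{equation}\label{eq:reflect}
dh=d\cL_1+m\,e^{-h}\,dy,
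\end{equation}
where $m\geq0$ does not change when $\cL_1$ is resampled. Thus $h$ is $\cL_1$ softly reflected off the barrier $\log m$. For fixed $t$ one can remove the drift by Girsanov's theorem. As $t\to\infty$, however, the scaled drift approaches a local time, and reflected Brownian motion is not absolutely continuous with respect to Brownian motion. So resampling $\cL_1$ alone gives no uniform bound. The approach of \cite{SV} resamples all the curves that the relevant paths visit, and its cost grows with their number.

\subsection{The two-curve exchange}
We resample only two curves, but take them from different ensembles. Cut the time interval at $t-\tau$. The top curve of the earlier part acts by the reflection \eqref{eq:reflect}, from left to right. The top curve of the later part, read backwards in time, acts on the result by a second soft reflection, from right to left. The solution at time $t$ depends on the two curves only through the twice reflected profile.

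Proposition~\ref{pro:exchange} says that this profile can also be produced with no barrier. To do so, one raises both curves by a common random function $\psi\geq0$. The image of the free measure under this map is dominated by the free measure, whatever the barrier is. Raising a curve only increases its Boltzmann weight. Once the barrier is gone, the profile at the cut is a Brownian motion, and invariance carries it to time $t$.

Two problems remain. First, the cost is proportional to the size of $\psi$, which has to be small outside a very rare event. We try many values of $\tau$ and use independence to find a good one. Second, the exchange acts on a bounded window, while at positive temperature every part of the profile affects the solution. We remove the distant parts by a separate change of measure.

\subsection{Outline}
Section~\ref{sec:Gibbs} lists the inputs and extends the Gibbs property to the KPZ sheet. Section~\ref{sec:framework} reduces Theorem~\ref{thm:main} to three propositions, which are proved in Sections~\ref{sec:Fav}, \ref{sec:far} and~\ref{sec:compare}. The jump ensemble and the exchange are developed in Sections~\ref{sec:jump} and~\ref{sec:exchange}.

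\subsection{Notation}
The letters $C,c$ denote positive universal constants which may change between occurrences. Numbered constants are universal and fixed. We write $\osc_If=\sup_If-\inf_If$.

\section{Gibbs property of the KPZ sheet}\label{sec:Gibbs}

\subsection{The sheet and the line ensemble}
For $\tau>0$ put
\[
Z_\tau(x,y)=Z(0,x;\tau,y),\qquad Z_\tau^\mu(y)=\int Z_\tau(x,y)\,\mu(dx),
\]
and $X_\tau(x,y)=\log Z_\tau(x,y)+(x-y)^2/(2\tau)+\tau/24$. We use the following known results.

\begin{enumerate}[label=\textbf{S\arabic*},leftmargin=1.2cm]
\item\label{S1} \cite{AKQ,AJRS} The field $Z$ is positive and continuous and satisfies the Chapman--Kolmogorov equation. Its restrictions to disjoint time intervals are independent, and $Z(s,\cdot\,;s+\tau,\cdot)$ has the law of $Z_\tau$. This law is invariant under $(x,y)\mapsto(y,x)$ and under diagonal translations. The law of $X_\tau(x,y)$ does not depend on $(x,y)$. For $x<x'$, the ratio $Z_\tau(x',y)/Z_\tau(x,y)$ is nondecreasing in $y$.

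\item\label{S2} \cite{BG} Let $B$ be a two-sided standard Brownian motion independent of $Z_\tau$, and let $\mu=e^Bdx$. Then $\log Z^\mu_\tau-\log Z_\tau^\mu(0)$ is a two-sided standard Brownian motion.

\item\label{S3} \cite{Wu24} Let $(\mathcal H_k^\tau)_{k\geq1}$ be the KPZ line ensemble of \cite{CH16}, whose top curve has the law of $\log Z_\tau(0,\cdot)$. For all $\tau>0$ and $k\geq1$, the stationary process $Y(y)=\mathcal H^\tau_k(y)+y^2/(2\tau)$ satisfies
\[
\bP\big(|Y(y)-Y(y')|>u|y-y'|^{1/2}\big)\leq Ce^{-cu^2}\qquad (y,y'\in\R,\ u\geq0).
\]

\item\label{S4} \cite{CG1,CG2} For $\tau\geq1$ and $u\geq0$ we have $\bP(|X_\tau(0,0)|>u\tau^{1/3})\leq Ce^{-cu^{3/2}}$. For each $\tau_*>0$ there are $C_*,c_*>0$ such that $\bP(X_\tau(0,0)<-u\tau^{1/3})\leq C_*e^{-c_*u^{5/2}}$ for all $\tau\geq\tau_*$ and $u\geq0$.
\end{enumerate}

We need \ref{S3} only for $k=1,2$. By Gaussian chaining it implies
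\begin{equation}\label{eq:chain}
\bP\big(\osc_IY>C\sqrt{\rho u}\big)\leq e^{-u}
\end{equation}
for $u\geq1$ and every interval $I$ of length $\rho$. By the symmetries in \ref{S1}, the field $X_\tau$ satisfies the increment bound in each variable. So \eqref{eq:chain} also holds for $X_\tau$ on a square of side $\rho$.

\subsection{Resampling the top curve}
A \emph{soft bridge} on $[a,b]$ above a continuous function $g$ is a Brownian bridge $B$ with given endpoints, reweighted by
\[
W(B)=\exp\Big(-\int_a^be^{g-B}\Big).
\]
This weight is at most $1$ and is increasing in $B$. For $w\in C_0([a,b])$ and a bounded measurable function $m\geq0$, define
\[
\cQ_m[w](y)\coloneqq e^{w(y)}\Big(1+\int_a^ye^{-w}m\Big).
\]
Then $Q=\cQ_m[w]$ is the unique positive continuous solution of
\begin{equation}\label{eq:Q}
\log Q(y)=w(y)+\int_a^y m/Q .
\end{equation}

The next proposition identifies the part of the sheet that stays fixed when the top curve is resampled. It is a limit of the geometric RSK isometry. Fuller descriptions of the sheet in terms of line ensembles are given in \cite{Wu23,DS}.

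\begin{proposition}\label{pro:Gibbs}
Fix $\tau>0$ and a root $x_0\in\R$, and let $\cL_1=\log Z_\tau(x_0,\cdot)$. On an extension of the probability space there are a continuous process $\cL_2$ and nonnegative functions $m^x$, $x>x_0$, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The pair $(\cL_1,\cL_2)$ has the law of $(\mathcal H_1^\tau,\mathcal H_2^\tau)(\cdot-x_0)$.
\item Each function $e^{-\cL_2}m^x$ is nondecreasing. For all $a<y$,
\begin{equation}\label{eq:rep}
e^{-\cL_1(y)}Z_\tau(x,y)=e^{-\cL_1(a)}Z_\tau(x,a)+\int_a^ye^{-\cL_1}m^x .
\end{equation}
\item For $a<b$, let $\Fext(a,b)$ be generated by $\cL_2$, the values of $\cL_1$ outside $(a,b)$, all the functions $m^x$, and $Z_\tau(x,y)$ for $x>x_0$ and $y\leq a$. Given $\Fext(a,b)$, the curve $\cL_1$ is a soft bridge on $[a,b]$ above $\cL_2$.
\end{enumerate}
\end{proposition}

\begin{proof}
For continuous $f=(f_1,\dots,f_n)$, define the O'Connell--Yor partition functions by $f[x\to(y,n)]=e^{f_n(y)-f_n(x)}$ and
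\begin{equation}\label{eq:OY}
f[x\to(y,k)]=\int_x^yf[x\to(u,k+1)]\,e^{f_k(y)-f_k(u)}\,du,\qquad 1\leq k<n.
\end{equation}
Let $B=(B_1,\dots,B_n)$ be independent two-sided Brownian motions. Let $V=(V_1,\dots,V_n)$ be the geometric RSK transform of their increments on $(x_0,\infty)$, so that $e^{V_1(y)}=B[x_0\to(y,1)]$. Three facts are known.
\begin{enumerate}[label=(\alph*)]
\item $B[x\to(y,1)]=V[x\to(y,1)]$ for $x_0<x<y$; see \cite{Cor,Wu23}.
\item Given $V_2,\dots,V_n$ and the values of $V_1$ outside a compact subinterval of $(x_0,\infty)$, the curve $V_1$ is a soft bridge above $V_2$ there; see \cite{OC,CH16}.
\item Put $y_n=y+\sqrt{n\tau}$. For suitable constants $c_n>0$ and $\alpha_n$, the field
\[
Z^n(x,y)=c_ne^{-\alpha_n(y-x)}B[x\to(y_n,1)]
\]
converges to $Z_\tau$ in finite-dimensional distributions \cite{Nic,Wu23,GRSS}. The curves $\cL_k^n(y)=V_k(y_n)-\alpha_n(y-x_0)+\log c_n$ converge jointly in law, locally uniformly, to $\mathcal H^\tau_k(\cdot-x_0)$ \cite{CH16,Nic}.
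\end{enumerate}

By (a) and \eqref{eq:OY} with $k=1$, the identity \eqref{eq:rep} holds for $Z^n$ and $\cL_1^n$ with
\[
m^{x,n}(y)=c_ne^{-\alpha_n(y-x)}V[x\to(y_n,2)].
\]
This function depends only on $V_2,\dots,V_n$. By \eqref{eq:OY} with $k=2$, the product $e^{-\cL_2^n}m^{x,n}$ is nondecreasing. By (a), the values $Z^n(x,y)$ for $y\leq a$ depend only on the curves to the left of $a$. So (b) gives (iii) for all large $n$.

We now let $n\to\infty$. Since the root is arbitrary, $Z^n$ has the monotone ratio property of \ref{S1}. On a square, each horizontal or vertical increment of $\log Z^n$ therefore lies between the corresponding increments along two sides. The four sides are tight, by (c) and the symmetry of the model under rotation by $\pi$. Hence $(Z^n,\cL_2^n)$ is tight for locally uniform convergence. Any subsequential limit $(Z_\tau,\cL_2)$ satisfies (i).

The Stieltjes integrals
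\[
\Gamma^{x,n}(y)=\int_0^ye^{\cL^n_1}\,d\big(e^{-\cL_1^n}Z^n(x,\cdot)\big)=\int_0^ym^{x,n}
\]
have monotone integrators. They converge jointly with $(Z^n,\cL^n_2)$ to the corresponding integrals $\Gamma^x$ of the limit. The primitive of $e^{-\cL_2}d\Gamma^x$ is a limit of convex functions, so it is convex. Define $e^{-\cL_2}m^x$ to be its right derivative. This gives (ii).

Finally, the law of a soft bridge is weakly continuous in its endpoints and its lower curve. Test the conditional law in (iii) against bounded continuous functions of finitely many conditioning variables, using $\Gamma^{x,n}$ in place of $m^{x,n}$. The resulting identities pass to the limit, which proves (iii).
\end{proof}

If $\mu$ is a finite measure with compact support in $(x_0,\infty)$, set $m^\mu=\int m^x\mu(dx)$. Integrating \eqref{eq:rep} gives, to the right of any point $a$,
\begin{equation}\label{eq:repmu}
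\frac{Z_\tau^\mu}{Z^\mu_\tau(a)}=\cQ_m\big[\cL_1-\cL_1(a)\big],\qquad m=\frac{m^\mu}{Z^\mu_\tau(a)} .
\end{equation}
The function $e^{-\cL_2}m^\mu$ is nondecreasing and locally integrable, so $m^\mu$ is locally bounded.

\section{Proof framework for Theorem \ref{thm:main}}\label{sec:framework}

\subsection{Scales and tame measures}
We discard events of probability about $e^{-\Lambda}$, where $\Lambda$ will be $\log\bP_\free(A)^{-1}$. The length and height associated with a duration $\tau$ are
\[
\ell=\tau^{2/3}\Lambda^{1/3},\qquad H=\tau^{1/3}\Lambda^{2/3}.
\]
They satisfy $\ell^2/\tau=H$ and $H^2/\ell=\Lambda$.

All durations below are at least a constant $\tau_*>0$ which depends only on $\kappa$ and $\eta$. We always assume $\Lambda\geq\Lambda_0$, where $\Lambda_0$ is large in terms of $\tau_*,s,M,\kappa,\eta$. It does not depend on $t,\mu$ or $A$. In particular,
\begin{equation}\label{eq:large}
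1\leq \ell,\,H,\,\Lambda\leq e^H .
\end{equation}
It matters that the constants $C,c$ do not depend on $\tau_*$. The following estimate is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:tail}
There is a universal $C_0$ such that for $\tau'\in[\tau/2,\tau]$ and integers $n\geq1$, the event
\[
\mathsf E_n=\big\{|X_{\tau'}(x,y)|\leq C_0nH\ \text{ for all } |x|\leq(n+2)\ell,\ |y|\leq3\ell\big\}
\]
has probability at least $1-e^{-n\Lambda}$.
\end{lemma}

Let $I_n=\{x:n\ell\leq|x|<(n+1)\ell\}$. Let $C_1\geq4$ be a universal constant, large enough for Lemma~\ref{lem:local} and for Section~\ref{sec:far}.

\begin{definition}
Let $\alpha\in(0,1)$ and let $n_0$ be an integer with $\alpha n_0\geq C_1$. A measure $\mu$ is \emph{$(\alpha,n_0)$-tame} at scale $\tau$ if $0<\mu([-\ell,\ell])\leq\mu((-n_0\ell,n_0\ell))<\infty$ and
\[
\mu(I_n)\leq e^{(1-\alpha)n^2H/2}\mu([-\ell,\ell])\qquad\text{for all } n\geq n_0.
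\]
\end{definition}

\begin{lemma}\label{lem:local}
Let $\mu$ be $(\alpha,n_0)$-tame at scale $\tau$, and let $n\geq n_0$. On $\mathsf E_n$, for all $|y|\leq3\ell$,
\[
\int_{I_n}Z_{\tau'}(x,y)\,\mu(dx)\leq e^{-\alpha n^2H/4}\int_{[-\ell,\ell]}Z_{\tau'}(x,y)\,\mu(dx).
\]
\end{lemma}

\begin{proof}
The quantity $(x-y)^2/(2\tau')$ is at least $(n-3)^2H/2$ for $x\in I_n$ and at most $16H$ for $|x|\leq\ell$. So the ratio of the two integrals is at most $\exp(-\alpha n^2H/2+CnH)$. Now use $\alpha n\geq C_1$.
\end{proof}

\subsection{The cutting times}
Fix $s,M,\kappa,\eta,t,\mu$ and $A$ as in Theorem~\ref{thm:main}, and let $\varepsilon=\bP_\free(A)$. For a function $f$ in the original coordinates, we write $f\in A$ if $t^{-1/3}(f(t^{2/3}\,\cdot)-f(0))$ belongs to $A$. By scaling, this event has probability $\varepsilon$ for Brownian motion. For any initial measure $\lambda$ put
\[
\varphi_\tau(\lambda)=\bP(\log Z^\lambda_\tau\in A).
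\]
This number is unchanged if $\lambda$ is multiplied by a constant.

We choose parameters in the following order.
\begin{itemize}
\item $N\geq 2C_1$ is a large universal integer.
\item $N_0\geq\max\{N,2C_1/\kappa\}$ is an integer such that $1+(1-\kappa)(n+1)^2/2\leq(1-\kappa/2)n^2/2$ for all $n\geq N_0$.
\item With $C_2$ a large universal constant, $K=\lceil C_2N\eta^{-2}\rceil$ and $\theta$ is defined by
\begin{equation}\label{eq:theta}
C_2N^2N_0\,\theta^{1/3}=\eta .
\end{equation}
\end{itemize}
For $0\leq j\leq K+1$, set $\tau_j=\theta^jt$ and $t_j=t-\tau_j$. Let $\ell_j,H_j$ be the length and height associated with $\tau_j$, and let $R_j=N\ell_j$. We take $\tau_*=\theta^{K+1}/2$. We take $\Lambda_0\geq M^3$ so large that $st^{2/3}\leq\ell_{K+1}$.

Definition~\ref{def:data} with $r=(n+1)\Lambda^{1/3}$ shows that $\mu$ is $(\kappa/2,N_0)$-tame at scale $t$. So is its restriction $\bar\mu$ to $(-N_0\ell_0,N_0\ell_0)$.

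\subsection{Three key propositions}
Section~\ref{sec:Fav} defines favorable events $\Fav_j$ for the solution started from $\bar\mu$. The event $\Fav_j$ depends only on the noise before time $t_j$. The first proposition says that some cutting time is favorable.

\begin{proposition}\label{pro:Fav}
$\bP\big(\bigcap_{j=2}^{K+1}\Fav_j^{\,c}\big)\leq CKe^{-\Lambda}$.
\end{proposition}

The second allows us to change a tame measure far from the origin.

\begin{proposition}\label{pro:far}
Let $\tau\in\{\tau_0,\dots,\tau_{K+1}\}$. Suppose that $\lambda$ and $\lambda'$ are $(\alpha,n_0)$-tame at scale $\tau$ and agree on $(-n_0\ell,n_0\ell)$. Then
\[
\varphi_\tau(\lambda)\leq2\varphi_\tau(\lambda')+e^{-\Lambda}.
\]
\end{proposition}

The third is the comparison at a favorable cutting time.

\begin{proposition}\label{pro:compare}
For $2\leq j\leq K+1$,
\[
\bP\big(\mathcal H^{\bar\mu}(t,\cdot)\in A,\ \Fav_j\big)\leq e^{C\eta\Lambda}(\varepsilon+e^{-\Lambda}).
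\]
\end{proposition}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:main}}]
Proposition~\ref{pro:far} gives $\varphi_t(\mu)\leq2\varphi_t(\bar\mu)+e^{-\Lambda}$. Together with the other two propositions, this yields
\[
\bP(\mathfrak h^{t,\mu}\in A)\leq CKe^{C\eta\Lambda}(\varepsilon+e^{-\Lambda})\qquad\text{for all }\Lambda\geq\Lambda_0.
\]
Since $C$ is universal, we may replace $\eta$ by $\eta/C$ from the start. If $0<\varepsilon\leq e^{-\Lambda_0}$, take $\Lambda=\log\varepsilon^{-1}$. If $\varepsilon=0$, let $\Lambda\to\infty$. Larger values of $\varepsilon$ are covered by increasing $D$. This proves \eqref{eq:main} and absolute continuity.

Let $A_u$ be the set where the density exceeds $u$. Then $u\bP_\free(A_u)\leq D\bP_\free(A_u)^{1-\eta}$, so $\bP_\free(A_u)\leq(D/u)^{1/\eta}$. This bounds the $L^p$ norm for $p<1/\eta$.
\end{proof}

\begin{proof}[{\bf Proof of Corollary~\ref{cor:limit}}]
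The densities are bounded in $L^2(\bP_\free)$. Testing against bounded continuous functions shows that every weak limit point is a density of $\mathfrak h$. So the densities converge weakly in $L^2$. Test them against $\one_A$.
\end{proof}

\section{Favorable event}\label{sec:Fav}

Put $x_\pm=\pm(N_0+1)\ell_0$. For $1\leq j\leq K+1$, let
\[
h_j=\log Z^{\bar\mu}_{t_j},\qquad h_j^\pm=\log Z_{t_j}(x_\pm,\cdot).
\]
By \ref{S1}, both $h_j-h_j^-$ and $h_j^+-h_j$ are nondecreasing.

\begin{definition}
The event $\Fav_j$ requires the following three conditions.
\begin{enumerate}[label=\textbf{C\arabic*},leftmargin=1.2cm]
\item\label{C1} $\osc_{[-n\ell_j,n\ell_j]}h_j^\pm\leq n^2H_j/100$ for both signs and all integers $n\geq N$.
\item\label{C2} $\osc_{[-2\ell_0,2\ell_0]}h_j^-\leq10N_0H_0$.
\item\label{C3} $\Delta_j\coloneqq(h_j-h_j^-)(R_j)-(h_j-h_j^-)(-R_j)\leq\eta H_j$.
\end{enumerate}
\end{definition}

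Condition \ref{C1} confines the relevant part of the profile to $[-R_j,R_j]$. Condition \ref{C2} controls the boundary data for the jump ensemble. Condition \ref{C3} bounds the total push that $h_j$ receives from its barrier, and hence the displacement in the exchange.

Call a continuous function $f$ \emph{regular} at scale $\tau$ if $\osc_{[-n\ell,n\ell]}f\leq n^2H/20$ for all $n\geq N$. The increments of $h_j$ lie between those of $h_j^-$ and $h_j^+$. So \ref{C1} makes both $h_j$ and $h_j^-$ regular at scale $\tau_j$.

\begin{lemma}\label{lem:regular}
Let $f$ be regular at scale $\tau$, let $R=N\ell$, and let $\zeta\geq e^{-2H}$. Then both
\[
e^fdx\qquad\text{and}\qquad e^f\one_{[-R,R]}dx+\zeta^{-1}e^{f(R)}\delta_R
\]
are $(1/2,N)$-tame at scale $\tau$.
\end{lemma}

\begin{proof}
For the first measure, the mass of $I_n$ divided by the mass of $[-\ell,\ell]$ is at most $e^{(n+1)^2H/20}$. For the second, the ratio is at most $e^{2H+N^2H/20}$ when $n=N$, and it is zero when $n>N$. These bounds are at most $e^{n^2H/4}$.
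\end{proof}

\begin{proof}[{\bf Proof of Proposition~\ref{pro:Fav}}]
Since $t_j\geq t/2$, the parabola $(y-x_\pm)^2/(2t_j)$ oscillates by at most $(\rho^2+4\rho|x_\pm|)/t$ on $[-\rho,\rho]$. For $\rho=n\ell_j$ this is at most
\[
\big(\theta n^2+4n(N_0+1)\theta^{1/3}\big)H_j .
\]
By \eqref{eq:chain}, the random part of $h_j^\pm$ oscillates by at most $CnH_j$ on the same interval, except with probability $e^{-n\Lambda}$. For $N$ and $C_2$ large and $n\geq N$, the sum of these two bounds is at most $n^2H_j/100$. The same argument with $\rho=2\ell_0$ handles \ref{C2}. So \ref{C1} and \ref{C2} hold for all $1\leq j\leq K+1$, except with probability $CKe^{-\Lambda}$.

For $j\geq2$, let $Z^{(j)}$ be the sheet between times $t_{j-1}$ and $t_j$, and let $X^{(j)}$ be the corresponding field $X$. Its duration is $(1-\theta)\tau_{j-1}$. Discarding a further probability $CKe^{-\Lambda}$, we may assume that each $Z^{(j)}$ satisfies all the events $\mathsf E_n$, $n\geq N$, at scale $\tau_{j-1}$.

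Write $R=R_j$ and $R'=R_{j-1}$. By \eqref{eq:theta}, $R\leq\ell_{j-1}$. Lemmas~\ref{lem:local} and~\ref{lem:regular} show that for $|y|\leq R$, at least half of the integral
\[
e^{h_j(y)}=\int e^{h_{j-1}(x)}Z^{(j)}(x,y)\,dx
\]
comes from $|x|\leq R'$. The same holds for $h^-_j$. The monotone ratio property then gives
\[
\Delta_j\leq\log4+\log\frac{Z^{(j)}(R',R)\,Z^{(j)}(-R',-R)}{Z^{(j)}(R',-R)\,Z^{(j)}(-R',R)}
=\log 4+\frac{4RR'}{(1-\theta)\tau_{j-1}}+\Xi_j,
\]
where
\[
\Xi_j=\big(X^{(j)}(R',R)-X^{(j)}(R',-R)\big)-\big(X^{(j)}(-R',R)-X^{(j)}(-R',-R)\big).
\]
The deterministic terms total at most $\log4+8N^2\theta^{1/3}H_j\leq\eta H_j/2$. Thus \ref{C3} can fail only if $\Xi_j>\eta H_j/2$. By \ref{S3},
\[
\bP(\Xi_j>\eta H_j/2)\leq Ce^{-c\eta^2H_j^2/R_j}=Ce^{-c\eta^2\Lambda/N}.
\]
The variables $\Xi_2,\dots,\Xi_{K+1}$ come from disjoint time intervals, so they are independent. By the choice of $K$, all $K$ of these events occur with probability at most $C^Ke^{-2\Lambda}\leq e^{-\Lambda}$.
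\end{proof}

\section{The soft jump ensemble}\label{sec:jump}

In this section $B$ is a soft bridge on an interval containing $[a,b]$, and $w=B-B(a)$ is its increment path on $[a,b]$. We factor $W=W_{\textup{jump}}W_{\textup{rest}}$, where $W_{\textup{rest}}$ is the interaction on $[a,b]$ and $W_{\textup{jump}}$ is the interaction outside. This is the decomposition of \cite{Wu21} with no poles inside the window. A similar choice was made for non-intersecting curves in \cite{Dau}. The estimates below are uniform in the lower curve.

The first lemma bounds the cost of raising the curve while its left endpoint is held fixed.

\begin{lemma}\label{lem:raise}
Let $B$ be a soft bridge on $[a,b+T]$. Then $w$ has a density $\varrho$ with respect to $\bP_\free$ with the following property. For all $w,\psi\in C_0([a,b])$ with $0\leq\psi\leq d$,
\[
\varrho(w)\leq\exp\Big(\frac{2d\,|B(a)+w(b)-B(b+T)|+d^2}{2T}\Big)\varrho(w+\psi).
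\]
\end{lemma}

\begin{proof}
The density is proportional to $\exp(-(B(a)+w(b)-B(b+T))^2/(2T))$ times two factors. One is $W_{\textup{rest}}(B(a)+w)$. The other is the mean of $W_{\textup{jump}}$ over a Brownian bridge on $[b,b+T]$ from $B(a)+w(b)$ to $B(b+T)$. Both factors are increasing in $w$, so only the Gaussian factor can decrease.
\end{proof}

The second lemma removes $W_{\textup{rest}}$ altogether. It allows the test function to depend on the curve to the left of the window.

\begin{lemma}\label{lem:jump}
Let $B$ be a soft bridge on $[a-T,b+T]$, and let $d_2\geq d_1\geq2\sqrt{b-a}$. Define
\[
\mathsf H=\big\{\sup|w|\leq d_1,\ |B(a)-B(a-T)|\leq d_2,\ |B(a)-B(b+T)|\leq d_2\big\}.
\]
For every measurable $\Phi\geq0$,
\[
\E\big[\one_{\mathsf H}\,\Phi(B|_{[a-T,a]},w)\big]\leq2e^{16d_1d_2/T}\sup_\gamma\E_\free\big[\Phi(\gamma,w)\big],
\]
where $\gamma$ ranges over continuous paths on $[a-T,a]$ starting from $B(a-T)$.
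\end{lemma}

\begin{proof}
Put $u=B(a)$. With respect to $du\otimes\bP_\free$, the pair $(u,w)$ has density
\[
\varrho(u,w)\propto\exp\Big(-\frac{(u-B(a-T))^2+(u+w(b)-B(b+T))^2}{2T}\Big)\,\overline W_{\textup{jump}}(u,u+w(b))\,W_{\textup{rest}}(u+w).
\]
Here $\overline W_{\textup{jump}}$ is the mean of $W_{\textup{jump}}$ over the two side bridges with the given inner endpoints. It is increasing in both arguments.

Let $(u,w)$ satisfy $\mathsf H$, and let $w'$ be any path with $\sup|w'|\leq d_1$. Then $u+2d_1+w'\geq u+w$. Replacing $(u,w)$ by $(u+2d_1,w')$ raises the two squares by at most $8d_1d_2$ and $24d_1d_2$. Therefore
\[
\varrho(u,w)\leq e^{16d_1d_2/T}\varrho(u+2d_1,w').
\]
Such paths $w'$ have Wiener measure at least $1/2$. Integrating over them gives $\varrho(u,w)\leq2e^{16d_1d_2/T}\varrho_1(u+2d_1)$, where $\varrho_1$ is the marginal density of $u$. Given $u$, the path $B|_{[a-T,a]}$ is independent of $w$. Since $\int\varrho_1=1$, the lemma follows.
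\end{proof}

\section{The two-curve exchange}\label{sec:exchange}

Fix $a<b$ and a bounded measurable function $m\geq0$ on $[a,b]$. For $w\in C_0([a,b])$ and $\zeta>0$, define a measure on $[a,b]$ by
\[
\mu_m(w,\zeta)\coloneqq\cQ_m[w](x)\,dx+\zeta^{-1}\cQ_m[w](b)\,\delta_b .
\]
For a finite measure $\lambda$ on $[a,b]$ and $\tilde w\in C_0([a,b])$, define the reflection from right to left,
\[
G[\lambda,\tilde w](x)\coloneqq\int_{[x,b]}e^{\tilde w(x')-\tilde w(x)}\lambda(dx').
\]
We give $\Omega=C_0([a,b])^2\times(0,\infty)$ the $\sigma$-finite measure
\[
\mathbf M=\bP_\free\otimes\bP_\free\otimes\nu,\qquad \nu(d\zeta)=e^{-\zeta}\,\frac{d\zeta}{\zeta}.
\]
Write $\Delta=\log\cQ_m[w]-w$. This function is nondecreasing and vanishes at $a$.

\begin{proposition}\label{pro:exchange}
There is a measurable map $S:\Omega\to\Omega$ of the form
\[
S(w,\tilde w,\zeta)=(w+\psi,\ \tilde w+\psi,\ \zeta'),\qquad 0\leq\psi\leq\Delta,\qquad\zeta'=\zeta e^{\psi(b)-\Delta(b)},
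\]
such that $\mathbf M\circ S^{-1}\leq\mathbf M$ and
\begin{equation}\label{eq:sameG}
G[\mu_m(w,\zeta),\tilde w]=G[\mu_0(w+\psi,\zeta'),\tilde w+\psi].
\end{equation}
\end{proposition}

The map is built from changes of variables $T_m$. That $T_0$ preserves measure is a version of the Matsumoto--Yor theorem \cite{MY}, which underlies the Burke property of \cite{OY}. The point here is that a barrier contributes only an additional factor bounded by $1$.

\begin{proof}
For $(w,\tilde w,\zeta)\in\Omega$, put $Q=\cQ_m[w]$ and $G=G[\mu_m(w,\zeta),\tilde w]$. Define
\[
Y=e^{\tilde w}G,\qquad z=Y(a),\qquad r=Q/G .
\]
Then $Y'=-Qe^{\tilde w}=-rY$, with $r(a)=1/z$ and $r(b)=\zeta$. Let
\[
T_m(w,\tilde w,\zeta)=(\beta,\tilde\beta,z),\qquad \beta=w+\int_a^\cdot r,\qquad\tilde\beta=\tilde w+\int_a^\cdot r .
\]
Since $Y=z\exp(-\int_a^\cdot r)$, we have
\begin{equation}\label{eq:G}
G=ze^{-\tilde\beta}.
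\end{equation}
Let $\mathbf M'=\bP_\free\otimes\bP_\free\otimes z^{-1}e^{-1/z}dz$.

\medskip
\noindent\underline{Step 1}: We show that $\mathbf M\circ T_m^{-1}\leq\mathbf M'$. For fixed paths,
\[
Y(b)=\zeta^{-1}Q(b)e^{\tilde w(b)}=z-\int_a^bQe^{\tilde w}.
\]
So $|d\zeta|/\zeta=dz/Y(b)$. In the coordinates $(w,\tilde w,z)$, the measure $\mathbf M$ therefore has density
\[
\one\{Y(b)>0\}\,e^{-r(b)}/Y(b)
\]
with respect to $\bP_\free\otimes\bP_\free\otimes dz$.

Fix $z$. The processes $Y(x)=z-\int_a^xQe^{\tilde w}$ and $r=Qe^{\tilde w}/Y$ are now adapted to the two Brownian motions. As long as $Y>0$, equation \eqref{eq:Q} and It\^o's formula give
\[
dr=r\,(dw+d\tilde w)+r\Big(\frac mQ+r+1\Big)dx,\qquad d\log Y=-r\,dx.
\]
On $\{Y(b)>0\}$ it follows that
\begin{equation}\label{eq:Ito}
\frac{e^{-r(b)}}{Y(b)}=\frac{e^{-1/z}}{z}\cdot\exp\Big(-\int_a^b r\,(dw+d\tilde w)-\int_a^b r^2\Big)\cdot\exp\Big(-\int_a^b\frac mG\Big).
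\end{equation}
The middle factor is the Girsanov density under which $\beta$ and $\tilde\beta$ become independent Brownian motions. The last factor is at most $1$.

To apply Girsanov's theorem, stop the drift when $r$ first reaches $[k,\infty)$. Let $\mathsf U_k$ be the event that this does not happen on $[a,b]$. The restriction of $\mathbf M$ to $\mathsf U_k$ then has image at most $\mathbf M'$. If $Y$ reaches zero then $\int r$ diverges, so $\mathsf U_k$ increases to $\{Y(b)>0\}$. Monotone convergence finishes Step 1.

\medskip
\noindent\underline{Step 2}: We show that $T_0$ is a bijection of $\Omega$ which carries $\mathbf M$ to $\mathbf M'$. When $m=0$ we have $Q=e^w$, so $r=z^{-1}\exp(\beta+\tilde\beta-\int_a^\cdot r)$. This equation has the unique solution
\begin{equation}\label{eq:r0}
r(x)=\frac{e^{\beta(x)+\tilde\beta(x)}}{z+\int_a^xe^{\beta+\tilde\beta}} .
\end{equation}
Conversely, given $(\beta,\tilde\beta,z)$, define $r$ by \eqref{eq:r0}. Set $w=\beta-\int_a^\cdot r$, $\tilde w=\tilde\beta-\int_a^\cdot r$ and $\zeta=r(b)$. Then $Y=z\exp(-\int_a^\cdot r)$ satisfies $-Y'=rY=e^{w+\tilde w}$, so this triple is a preimage. Hence $T_0$ is a bijection with a measurable inverse.

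The last factor in \eqref{eq:Ito} now equals $1$. Moreover, $\mathsf U_k$ is the event that the functional \eqref{eq:r0} of the shifted paths stays below $k$. So the image of $\mathbf M$ restricted to $\mathsf U_k$ is exactly $\mathbf M'$ restricted to that event. These events increase to $\Omega$.

\medskip
\noindent\underline{Step 3}: Put $S=T_0^{-1}\circ T_m$. The first two steps give $\mathbf M\circ S^{-1}\leq\mathbf M$, and \eqref{eq:G} gives \eqref{eq:sameG}.

Let $r^0$ be the function $r$ associated with the image point and $m=0$. Both paths are shifted by $\psi=\int_a^\cdot(r-r^0)$. We have $r=e^{w+\Delta}/G$ and $r^0=e^{w+\psi}/G$. Therefore $\zeta'=r^0(b)=\zeta e^{\psi(b)-\Delta(b)}$ and
\[
\psi'=\frac{e^w}{G}\big(e^\Delta-e^\psi\big),\qquad\psi(a)=0.
\]
The function $\psi$ increases wherever it is negative, and $\psi-\Delta$ decreases wherever it is positive. Hence $0\leq\psi\leq\Delta$.
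\end{proof}

\section{Proof of Proposition \ref{pro:far}}\label{sec:far}

Let $\lambda_n$ be the restriction of $\lambda$ to $(-n\ell,n\ell)$. We change the measure on one set $I_n$ at a time.

\begin{lemma}\label{lem:onestep}
Let $n\geq n_0$, and let $(\sigma,\sigma')$ be $(\lambda_n,\lambda_{n+1})$ or $(\lambda_{n+1},\lambda_n)$. With $\delta=e^{-\alpha n^2H/8}$,
\[
\varphi_\tau(\sigma)\leq e^{2\delta^{1/4}}\varphi_\tau(\sigma')+4e^{-n\Lambda}.
\]
\end{lemma}

\begin{proof}[{\bf Proof of Proposition~\ref{pro:far}}]
Apply Lemma~\ref{lem:onestep} repeatedly to go from $\lambda_n$ down to $\lambda_{n_0}=\lambda'_{n_0}$, and then up to $\lambda_n'$. For large $\Lambda$, the factors have product at most $2$ and the errors total at most $e^{-\Lambda}$. So $\varphi_\tau(\lambda_n)\leq2\varphi_\tau(\lambda'_n)+e^{-\Lambda}$ for all $n\geq n_0$.

This holds for every Borel set $A$, and hence for all continuous test functions with values in $[0,1]$. By Lemmas~\ref{lem:tail} and~\ref{lem:local} and the Borel--Cantelli lemma, $Z_\tau^{\lambda_n}\to Z_\tau^\lambda$ uniformly on $[0,\ell]$ almost surely. The same is true for $\lambda'$. The inequality for continuous test functions passes to the limit. It extends to indicators by approximation in $L^1$ of the sum of the two limiting laws.
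\end{proof}

\begin{proof}[{\bf Proof of Lemma~\ref{lem:onestep}}]
We may assume $\lambda(I_n)>0$. Apply Proposition~\ref{pro:Gibbs} with root $x_0=-(n+2)\ell$. Since $\delta\leq e^{-C_1nH/8}$, each factor $e^{CnH}$ below is smaller than any fixed negative power of $\delta$ once $C_1$ is large. We use \eqref{eq:large} to absorb powers of $n,\ell,H$ and $\Lambda$ into such factors.

\medskip
\noindent\underline{Step 1}: We define a good event. On $\mathsf E_n$ we have
\begin{equation}\label{eq:osc}
\osc_{[-3\ell,3\ell]}\log Z_\tau(x,\cdot)\leq CnH\qquad\text{for }|x|\leq(n+2)\ell .
\end{equation}
The same bound follows for the solution from any measure carried by these points. By \eqref{eq:chain}, $\osc_{[0,2\ell]}\cL_2\leq CnH$ except with probability $e^{-n\Lambda}$.

Let $U=\int_0^{2\ell}e^{\cL_2-\cL_1}$. Let $\chi$ equal $1$ on $[0,2\ell]$, vanish at $-\ell$ and $3\ell$, and be linear in between. Adding $\chi$ to $\cL_1$ multiplies the Boltzmann weight on $[-\ell,3\ell]$ by at least $e^{U/2}$. The Gibbs property and the Cameron--Martin formula give
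\[
\E\exp\Big(\frac U2-\int\chi'\,d\cL_1-\frac1\ell\Big)\leq1 .
\]
On $\mathsf E_n$ the integral is at most $CnH$. Markov's inequality yields $\bP(\mathsf E_n,\,U>e^{CnH})\leq e^{-n\Lambda}$. Thus the event
\[
\mathsf G=\mathsf E_n\cap\{\osc_{[0,2\ell]}\cL_2\leq CnH\}\cap\{U\leq e^{CnH}\}
\]
has probability at least $1-3e^{-n\Lambda}$.

\medskip
\noindent\underline{Step 2}: We compare the two barriers. Let $\pi$ be a nonzero finite measure on $[-(n+1)\ell,(n+1)\ell]$. Since $e^{-\cL_2}m^\pi$ is nondecreasing, on $\mathsf G$ we have $m^\pi(y)\leq e^{CnH}m^\pi(y')$ for $0\leq y\leq\ell\leq y'\leq2\ell$. By \eqref{eq:rep},
\[
\int_\ell^{2\ell}e^{\cL_1(2\ell)-\cL_1}m^\pi\leq Z_\tau^\pi(2\ell).
\]
Together with \eqref{eq:osc}, this gives
\begin{equation}\label{eq:mbound}
m^\pi/Z^\pi_\tau(0)\leq e^{CnH}\qquad\text{on }[0,\ell].
\end{equation}

Put $m=m^\sigma/Z_\tau^\sigma(0)$ and $m'=m^{\sigma'}/Z_\tau^{\sigma'}(0)$. The normalized barrier of $\lambda_{n+1}$ is a convex combination of those of $\lambda_n$ and $\lambda|_{I_n}$. By Lemma~\ref{lem:local}, the second has weight at most $\delta^2$. So \eqref{eq:mbound} shows that $|m-m'|\leq\delta^2e^{CnH}$ on $[0,\ell]$ when $\mathsf G$ occurs.

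Let $w=\cL_1-\cL_1(0)$ on $[0,\ell]$. Let $v$ be $(m-m')/\cQ_m[w]$ truncated to $[-\delta,\delta]$, and put $V=\int_0^\cdot v$. On $\mathsf G$ we have $\cQ_m[w]\geq e^{-CnH}$, so the truncation has no effect. Uniqueness in \eqref{eq:Q} then gives
\begin{equation}\label{eq:match}
\cQ_m[w]=\cQ_{m'}[w+V]\qquad\text{on }\mathsf G.
\end{equation}

\medskip
\noindent\underline{Step 3}: We bound the cost of this shift. Condition on $\Fext(0,2\ell)$. Then $m$ and $m'$ are fixed, and $v$ is a bounded process adapted to $w$. On $[\ell,2\ell]$, write $\cL_1$ as its chord plus a path $\omega$ vanishing at both ends. With respect to Wiener measure times Brownian bridge measure, $(w,\omega)$ has density
\[
\varrho(w,\omega)\propto\exp\Big(-\frac{(\cL_1(2\ell)-\cL_1(\ell))^2}{2\ell}-U\Big).
\]

Let $|q|\leq\delta^{-1/2}$. Replacing $w$ by $w+qV$, with $\omega$ fixed, moves the curve by at most $\delta^{1/2}\ell\leq1$. On $\mathsf G$ this lowers $\log\varrho$ by at most $\delta^{1/2}e^{CnH}$. Also $q^2\int_0^\ell v^2\leq\delta\ell$. These two quantities total at most $\delta^{1/4}$. Apply Girsanov's theorem under Wiener measure to the function $\varrho\,\Phi$, where $\Phi\geq0$ is measurable. We obtain
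\begin{equation}\label{eq:Girsanov}
\E\Big[\one_{\mathsf G}\,\Phi(w+qV)\,e^{-q\int v\,dw}\,\Big|\,\Fext\Big]\leq e^{\delta^{1/4}}\,\E[\Phi(w)\,|\,\Fext].
\end{equation}

First take $\Phi=1$ and $q=-\delta^{-1/2}$. Markov's inequality gives
\[
\bP\Big(\mathsf G,\ \int v\,dw>\delta^{1/4}\Big)\leq\exp(1-\delta^{-1/4})\leq e^{-n\Lambda}.
\]
Next take $q=1$ and $\Phi(w)=\one\{\log\cQ_{m'}[w]\in A\}$. By \eqref{eq:repmu}, \eqref{eq:match} and \eqref{eq:Girsanov},
\[
\bP\Big(\log Z_\tau^\sigma\in A,\ \mathsf G,\ \int v\,dw\leq\delta^{1/4}\Big)\leq e^{2\delta^{1/4}}\varphi_\tau(\sigma').
\]
Adding the probabilities of the discarded events proves the lemma.
\end{proof}

\section{Proof of Proposition \ref{pro:compare}}\label{sec:compare}

Fix $j$, and write $\tau,\ell,H,R,\varphi$ for $\tau_j,\ell_j,H_j,R_j,\varphi_{\tau_j}$. Let $[a,b]=[-R,R]$. Put $I=[e^{-H},1]$ and $I'=[e^{-2H},1]$, so that
\begin{equation}\label{eq:nu}
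\nu(I)\geq H/e,\qquad\nu(I')\leq2H.
\end{equation}
By \ref{S1}, the probability to be bounded is
\[
P\coloneqq\E\big[\one_{\Fav_j}\,\varphi(e^{h_j}dx)\big].
\]

\begin{proof}[{\bf Proof of Proposition~\ref{pro:compare}}]
\noindent\underline{Step 1}: We make the top curve of the earlier part Brownian. Apply Proposition~\ref{pro:Gibbs} to $Z_{t_j}$ with root $x_-$, so that $\cL_1=h_j^-$. Let $w=\cL_1-\cL_1(a)$ on $[a,b]$. By \eqref{eq:repmu},
\[
e^{h_j-h_j(a)}=\cQ_m[w]\quad\text{on }[a,b],\qquad m=e^{-h_j(a)}m^{\bar\mu}.
\]
Hence $\Delta(b)=\Delta_j$, in the notation of Section~\ref{sec:exchange}. On $\Fav_j$, the path $w$ belongs to
\[
\mathcal W_m=\big\{w:\ \osc_{[a,b]} w\leq N^2H/100,\ \ \log\cQ_m[w](b)-w(b)\leq\eta H\big\}.
\]
Also $h_j$ is regular on $\Fav_j$. Lemma~\ref{lem:regular} and Proposition~\ref{pro:far} therefore give
\[
\varphi(e^{h_j}dx)\leq2\varphi(\mu_m(w,\zeta))+e^{-\Lambda}\qquad\text{for all }\zeta\in I.
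\]
Average this over $I$ with respect to $\nu$.

Now condition on $\Fext(a-\ell_0,b+\ell_0)$. By \eqref{eq:rep}, the barrier $m$ is then a function of the curve $\cL_1$ on $[a-\ell_0,a]$. Apply Lemma~\ref{lem:jump} with
\[
T=\ell_0,\qquad d_1=N^2H,\qquad d_2=10N_0H_0.
\]
Since $R\leq\ell_0$, conditions \ref{C1} and \ref{C2} imply the event $\mathsf H$ of that lemma. By \eqref{eq:theta}, we have $d_1\leq d_2$ and $16d_1d_2/T=160N^2N_0\theta^{j/3}\Lambda\leq\eta\Lambda$. We conclude that
\begin{equation}\label{eq:step1}
P\leq4e^{\eta\Lambda}\sup_m\frac{J(m)}{\nu(I)}+e^{-\Lambda},\qquad
J(m)\coloneqq\E_\free\int_I\one_{\mathcal W_m}(w)\,\varphi(\mu_m(w,\zeta))\,\nu(d\zeta).
\end{equation}
The supremum is over deterministic bounded measurable functions $m\geq0$. Fix one.

\medskip
\noindent\underline{Step 2}: We express $\varphi$ through the top curve of the later part. By \ref{S1}, Proposition~\ref{pro:Gibbs} applies to the transposed sheet. Take the root $-\ell$, so that the top curve is $\tilde\cL_1(x)=\log Z_\tau(x,-\ell)$. Denote the barriers by $\tilde m^y$, $y>-\ell$. Let $\tilde{\mathcal F}$ be the exterior $\sigma$-algebra of the interval $(a,b+R)$, and let $\tilde w=\tilde\cL_1-\tilde\cL_1(a)$ on $[a,b]$. For $x\in[a,b]$ and $y\geq0$, the identity \eqref{eq:rep} reads
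\[
Z_\tau(x,y)=e^{\tilde w(x)}\Big(Z_\tau(a,y)+\int_a^xe^{-\tilde w}\tilde m^y\Big).
\]
Integrate this against a finite measure $\lambda$ on $[a,b]$. With $G=G[\lambda,\tilde w]$, Fubini's theorem gives
\[
Z_\tau^\lambda(y)=Z_\tau(a,y)\,G(a)+\int_a^b\tilde m^y(x)\,G(x)\,dx .
\]
The coefficients are $\tilde{\mathcal F}$-measurable. So $\one\{\log Z_\tau^\lambda\in A\}=\Psi(G)$ for an $\tilde{\mathcal F}$-measurable functional $\Psi$ which does not depend on $\lambda$. Let $\varrho$ be the conditional density of $\tilde w$ given by Lemma~\ref{lem:raise}. Then
\begin{equation}\label{eq:phi}
\varphi(\lambda)=\E\int\Psi\big(G[\lambda,\tilde w]\big)\,\varrho(\tilde w)\,\bP_\free(d\tilde w).
\end{equation}

By \eqref{eq:chain}, the event
\[
\mathsf B=\big\{|\tilde\cL_1(a)+\tilde w(b)-\tilde\cL_1(b+R)|\leq CN^2H\big\}
\]
has probability at least $1-e^{-\Lambda}$. Recall that $N$ is universal and $H^2/\ell=\Lambda$. On $\mathsf B$, Lemma~\ref{lem:raise} with $T=R$ gives
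\begin{equation}\label{eq:cost}
\varrho(\tilde w)\leq e^{C\eta\Lambda}\varrho(\tilde w+\psi)\qquad\text{for all $\psi\in C_0([a,b])$ with }0\leq\psi\leq\eta H .
\end{equation}

\medskip
\noindent\underline{Step 3}: We remove the barrier. By \eqref{eq:phi},
\[
J(m)\leq\nu(I)e^{-\Lambda}+\E\int_\Omega\one_{\mathcal W_m}(w)\one_I(\zeta)\one_{\mathsf B}\,\Psi\big(G[\mu_m(w,\zeta),\tilde w]\big)\varrho(\tilde w)\,d\mathbf M .
\]
Let $\mathcal W'=\{w:\osc_{[a,b]}w\leq N^2H/50\}$ and
\[
\Theta(w,\tilde w,\zeta)=\one_{\mathcal W'}(w)\one_{I'}(\zeta)\,\Psi\big(G[\mu_0(w,\zeta),\tilde w]\big)\varrho(\tilde w).
\]
Apply the map $S$ of Proposition~\ref{pro:exchange}. If $w\in\mathcal W_m$ and $\zeta\in I$, then $0\leq\psi\leq\Delta\leq\eta H$. Thus $w+\psi\in\mathcal W'$ and $\zeta'\in I'$. By \eqref{eq:sameG} and \eqref{eq:cost}, the integrand above is at most $e^{C\eta\Lambda}\,\Theta\circ S$. Using $\mathbf M\circ S^{-1}\leq\mathbf M$ and then \eqref{eq:phi} again, we get
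\begin{equation}\label{eq:step3}
J(m)\leq\nu(I)e^{-\Lambda}+e^{C\eta\Lambda}\int_{I'}\E_\free\big[\one_{\mathcal W'}(w)\,\varphi(\mu_0(w,\zeta))\big]\,\nu(d\zeta).
\end{equation}

\medskip
\noindent\underline{Step 4}: We use the invariance of Brownian motion. Extend $w$ beyond both ends of $[a,b]$ by independent Brownian increments, and call the result $B$. Outside an event of probability $e^{-\Lambda}$, which is independent of $w$, the oscillations of $B$ on $[-n\ell,a]$ and on $[b,n\ell]$ are at most $CnH\leq n^2H/100$ for all $n\geq N$. If in addition $w\in\mathcal W'$, then $B$ is regular. For $\zeta\in I'$, Lemma~\ref{lem:regular} and Proposition~\ref{pro:far} then give
\[
\varphi(\mu_0(w,\zeta))\leq2\varphi(e^Bdx)+e^{-\Lambda}.
\]
By \ref{S2}, $\E\,\varphi(e^Bdx)=\varepsilon$. So the expectation in \eqref{eq:step3} is at most $2(\varepsilon+e^{-\Lambda})$. Combining \eqref{eq:nu}, \eqref{eq:step1} and \eqref{eq:step3}, we obtain
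\[
P\leq Ce^{C\eta\Lambda}(\varepsilon+e^{-\Lambda}).
\]
For $\Lambda\geq\Lambda_0$ the leading constant can be absorbed into the exponential.
\end{proof}

\appendix
\section{Tail estimates}\label{app}

\begin{proof}[{\bf Proof of Lemma~\ref{lem:tail}}]
We first show that there is a universal $C$ such that
\begin{equation}\label{eq:onepoint}
\bP\big(|X_\tau(0,0)|>C\tau^{1/3}u^{2/3}\big)\leq e^{-u}\qquad\text{for }\tau\geq\tau_*,\ u\geq u_0(\tau_*).
\end{equation}
For $\tau\geq1$ this is the first part of \ref{S4}. Let $\tau_*\leq\tau\leq1$. By the second part, the lower tail is at most $C_*e^{-c_*u^{5/3}}$, which is less than $e^{-u}/2$ for large $u$.

For the upper tail, put $\hat Z=\sqrt{2\pi\tau}\,Z_\tau(0,0)$. The moment formula of \cite{BC} states that $\E\hat Z^k=\E\exp(\sum_{i<i'}L_{ii'})$. Here $L_{ii'}=\int_0^\tau\delta_0(b_i-b_{i'})$, and $b_1,\dots,b_k$ are independent Brownian bridges from $0$ to $0$ on $[0,\tau]$. Since $\bP(L_{12}>x)=e^{-x^2/\tau}$, we have $\E e^{qL_{12}}\leq2e^{q^2\tau/2}$.

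For even $k$, the pairs $(i,i')$ split into $k-1$ perfect matchings. Within one matching the local times are independent. H\"older's inequality gives
\[
\E\hat Z^k\leq\big(\E e^{(k-1)L_{12}}\big)^{k/2}\leq e^{k+k^3\tau/4}.
\]
Choose an even $k$ between $(u/\tau)^{1/3}$ and $2(u/\tau)^{1/3}$. For large $u$ we have $k\leq u$, so $\E\hat Z^k\leq e^{3u}$. Markov's inequality yields $\bP(\log\hat Z>5\tau^{1/3}u^{2/3})\leq e^{-2u}$. The difference between $\log\hat Z$ and $X_\tau(0,0)$ is bounded in terms of $\tau_*$. This proves \eqref{eq:onepoint}.

Now apply \eqref{eq:onepoint} to $X_{\tau'}(0,0)$ with $u=2n\Lambda$. Apply \eqref{eq:chain} with the same $u$ to $X_{\tau'}$ on the square $[-3n\ell,3n\ell]^2$. Both thresholds are at most $CnH$, and the two failure probabilities sum to less than $e^{-n\Lambda}$.
\end{proof}

\end{document}
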